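\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\wM}{\widetilde M}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[The Yamabe invariant of blown-up ruled surfaces]{The Yamabe invariant of blown-up ruled surfaces and $1$-dimensional surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed oriented $4$-manifold with Yamabe invariant $\sigma(M)$.
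Suppose that the intersection form of $M$ has rank one on the homology classes
of $2$-spheres. We prove that
$$\sigma(M)\le 12\sqrt2\,\pi,$$
and that equality holds if, in addition, $M$ arises from $\CP$ by surgeries of
dimensions $0$ and $1$.

This determines the Yamabe invariant of the one-point blow-up of every ruled
surface over a curve of positive genus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout the article $M$ is a closed connected oriented manifold of
dimension~$4$. The Yamabe constant of a metric $g$ on $M$ and the Yamabe
invariant of $M$ are
$$\mu(M,g):=\inf_{\tilde g\in[g]}
\frac{\int_M\Scal_{\tilde g}\,dv_{\tilde g}}{\Vol(M,\tilde g)^{1/2}},
\qquad \sigma(M):=\sup_g\mu(M,g),$$
see \cite{Kob,Sch}. One always has $\sigma(M)\le\sigma(S^4)=8\sqrt6\,\pi$, and
LeBrun \cite{LeB97} proved that $\sigma(\CP)=12\sqrt2\,\pi$.

A $k$-dimensional surgery removes an embedded $S^k\times B^{4-k}$ from $M$ and
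glues in $B^{k+1}\times S^{3-k}$. All surgeries below respect orientations. We
denote by
$$P(M)\subset H_2(M;\R)$$
the image of $\pi_2(M)$ under the Hurewicz map. The restriction of the
intersection form to $P(M)$ is called the \emph{spherical intersection form}.
It may be degenerate. Its rank is the rank of $P(M)$ minus the rank of the
radical.

Surgery formulas bound $\sigma$ from below. To calculate a positive Yamabe
invariant one also needs a sharp upper bound valid in every conformal class,
and few such bounds are known. Our aim is to prove one which persists under a
large class of $1$-dimensional surgeries.

\begin{theorem}\label{main}
Assume that the spherical intersection form of $M$ has rank one.
\begin{enumerate}[\rm(a)]
\item We have $\sigma(M)\le12\sqrt2\,\pi$.
\item If $M$ is obtained from $\CP$ by finitely many surgeries of dimensions
$0$ and $1$, then
$$\sigma(M)=12\sqrt2\,\pi.$$
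If moreover $\pi_1(M)$ is infinite, no conformal class attains this value.
\end{enumerate}
\end{theorem}

The hypothesis puts no bound on the Betti numbers of $M$, and it allows very
complicated fundamental groups.

\begin{corollary}\label{groups}
Let $\Gamma$ be a group that has a presentation with $p$ generators and $q$
relators, where $p-q=b_1(\Gamma)-b_2(\Gamma)$. Then there is a closed oriented
$4$-manifold $M$ with $\pi_1(M)\cong\Gamma$ and $\sigma(M)=12\sqrt2\,\pi$.
\end{corollary}

This applies to $\Z^n$, to finite cyclic groups and to the fundamental group
of any finite aspherical $2$-complex. The last class contains surface groups,
knot groups, and groups with unsolvable word problem \cite{CM}.

The main application concerns complex surfaces. A \emph{ruled surface} is a
holomorphic $\mathbb{CP}^1$-bundle over a compact connected Riemann surface.

\begin{theorem}\label{ruled}
Let $X$ be a ruled surface over a curve of genus at least $1$, and let
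$X_k=X\#k\CPb$ be its blow-up at $k$ points. Then
$$\sigma(X_1)=12\sqrt2\,\pi<8\sqrt5\,\pi<\sigma(X).$$
For all $k\ge1$ we have $12\sqrt2\,\pi\le\sigma(X_k)\le4\pi\sqrt{2k+16}$.
\end{theorem}

Thus a single blow-up strictly lowers the Yamabe invariant of $X$. For
K\"ahler surfaces of non-negative Kodaira dimension, by contrast, blowing up
does not change it \cite{LeB99}. In genus $0$ our method does not give the
exact value, but it comes within $1.4$ per cent.

\begin{theorem}\label{delpezzo}
The one-point blow-up $\CP\#2\CPb$ of $\mathbb{CP}^1\times\mathbb{CP}^1$ satisfies
$$53.31\ldots=12\sqrt2\,\pi\le\sigma(\CP\#2\CPb)\le2\sqrt{74}\,\pi=54.04\ldots.$$
\end{theorem}

We now describe how these results relate to earlier work.

In dimension $3$, the Yamabe invariant of $\mathbb{RP}^3$ was calculated by
Bray and Neves \cite{BN}. Connected sums were treated in \cite{AN}, and lens
spaces and spherical space forms in the recent preprints \cite{MWYZ,Lor}.
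Ammann and Humbert \cite{AH} proposed to bound $\sigma$ from above by means of
the Dirac operator of a spin manifold, and they studied the resulting
$\tau$-invariant under $0$-dimensional surgery. Our bound also comes from a
Dirac operator, but from a twisted one on the universal covering.

The closest predecessor is the article of Gursky and LeBrun \cite{GL}. They
recovered $\sigma(\CP)$ from the index theorem for spin$^c$ Dirac operators,
and proved
$$12\sqrt2\,\pi\le\sigma\bigl(k\CP\#m(S^1\times S^3)\bigr)\le4\pi\sqrt{2k+16}.$$
This is sharp for $k=1$. Their estimate involves the length of the self-dual
part of an integral characteristic class. If the intersection form is
definite, this length is a topological quantity. A $1$-dimensional surgery
typically makes the form indefinite, and the length then depends on the metric.
As far as we know, no Yamabe invariant strictly between $0$ and $\sigma(S^4)$
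had been calculated for a $4$-manifold with indefinite intersection form, or
for an algebraic surface other than $\CP$.

We keep the curvature estimate of \cite{GL}, but we require integrality only
on $2$-spheres. The remaining periods of the class become real parameters, and
we choose them, separately for each metric, so that the class is self-dual.
Twisting by non-integral classes on a universal covering is Gromov's version
\cite{Gro} of an argument of Vafa and Witten \cite{VW}.

For the lower bound we use Kobayashi's inequality for $0$-dimensional surgery
\cite{Kob} and the surgery formula of Ammann, Dahl and Humbert
\cite{ADH1,ADH2}. This formula contains a threshold $\Lambda_{4,1}$. The bound
$\Lambda_{4,1}\ge38.9$ of \cite{ADH3}, which builds on \cite{PR}, is too weak
for our purpose, so we prove that $\Lambda_{4,1}>8\sqrt5\,\pi=56.19\ldots$.

We do not determine $\sigma(X)$, or $\sigma(X_k)$ for $k\ge2$, or the exact
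value in Theorem~\ref{delpezzo}. Note that
$\sigma(X_2)=12\sqrt2\,\pi$ would imply $\sigma(\CP\#\CP)=12\sqrt2\,\pi$, which
was left open in \cite{GL}.

The article is organized as follows. Section~\ref{prelim} fixes notation and
states the results that we quote. The upper bound for Yamabe constants is
proved in Section~\ref{upper}, and the surgery threshold is estimated in
Section~\ref{lower}. Section~\ref{proofmain} contains the proofs of
Theorem~\ref{main} and Corollary~\ref{groups}. Complex surfaces are treated in
Section~\ref{surfaces}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
Laplacians are non-negative operators. The conformal Laplacian of a
Riemannian $4$-manifold $(N,g)$ is $L_g=6\Delta_g+\Scal_g$, and
$\Scal_{u^2g}=u^{-3}L_gu$. Whether or not $N$ is compact, we set
$$\mu(N,g):=\inf_u\frac{\int_N\bigl(6|du|^2+\Scal_gu^2\bigr)\,dv_g}{\|u\|_{L^4}^2},$$
where $u\ne0$ runs over the Lipschitz functions with compact support. For
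closed manifolds this is the Yamabe constant. We write $S^2$ for the unit
sphere and $\HH^2_\kappa$ for the simply connected complete surface of
curvature $-\kappa^2$, so that $\HH^2_0=\R^2$.

\subsection{Self-dual classes}
We identify $H_2(M;\R)$ and $H^2(M;\R)$ by Poincar\'e duality. The intersection
form is written $a\cdot b$, and its signature is $\sign(M)=b^+-b^-$. A metric
$g$ splits $H^2(M;\R)=H_g^+\oplus H_g^-$ into the classes of self-dual and
anti-self-dual harmonic forms. For $c=c^++c^-$ we let $|c^\pm|$ be the
$L^2$-norm of the harmonic representative of $c^\pm$, with the convention
$|e^1\wedge e^2|=1$ for orthonormal $e^1,e^2$. Then
\begin{equation}\label{square}
c^2=|c^+|^2-|c^-|^2 .
\end{equation}

\subsection{Spin$^c$ structures on the universal covering}
We call a real class $c\in H^2(M;\R)$ \emph{admissible} if
$$c\cdot s\in\Z\quad\text{and}\quad c\cdot s\equiv s\cdot s\pmod 2
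\qquad\text{for all }s\in P(M).$$
Let $\wM$ be the universal covering of $M$. We use the same symbol for a metric
or a form on $M$ and for its lift to $\wM$.

\begin{lemma}\label{spinc}
Let $\gamma$ be a closed $2$-form representing an admissible class $c$. Then
$\wM$ has a spin$^c$ structure whose determinant line bundle carries a unitary
connection of curvature $-2\pi i\gamma$. For any metric on $M$, each deck
transformation lifts to a unitary automorphism of the spinor bundle which
preserves the chirality and commutes with the Dirac operator.
\end{lemma}

\begin{proof}
Since $\wM$ is simply connected, $H_2(\wM;\Z)=\pi_2(M)$ and
$H^2(\wM;G)=\Hom(\pi_2(M),G)$ for every abelian group $G$. So the lift of $c$
comes from a unique integral class. By Wu's formula $w_2(M)$ takes the value
$s\cdot s$ mod $2$ on a sphere $s$. Hence this integral class reduces to
$w_2(\wM)$, and it is the first Chern class of a spin$^c$ structure. Any closed
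form in the class is realized as $\frac{i}{2\pi}$ times the curvature of a
connection.

The group $H^2(\wM;\Z)$ has no torsion and $H^1(\wM;\R)=0$. Therefore the
spin$^c$ structure with its connection is determined by $\gamma$ up to
isomorphism. As deck transformations preserve $\gamma$ and the metric, they
lift.
\end{proof}

The lifts are unique only up to a constant phase, so the structure need not
descend to $M$.

\subsection{The $L^2$-index theorem}
Let $D^\pm$ be the chiral parts of the Dirac operator $D$ of
Lemma~\ref{spinc}. The pointwise trace of the orthogonal projection onto the
$L^2$-kernel of $D^\pm$ is a function on $\wM$ that descends to $M$. Denote its
integral over $M$ by $h^\pm\ge0$. We need the following form of Atiyah's
$L^2$-index theorem \cite{At}, see \cite[Section 2.3]{Gro}.

\begin{theorem}\label{index}
$h^+-h^-=\frac18\bigl(c^2-\sign(M)\bigr)$.
\end{theorem}

Let us recall why the phases are harmless. They cancel in the pointwise
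supertrace of $e^{-tD^2}$, and in the pointwise norm of the kernel of
$B_t=D^+e^{-tD^-D^+/2}$. The latter function is therefore invariant under the
diagonal action of $\pi_1(M)$ on $\wM\times\wM$. It follows that the pointwise
traces of $B_t^*B_t$ and $B_tB_t^*$ have the same integral over $M$. This says
that the integral over $M$ of the supertrace of $e^{-tD^2}$ does not depend on
$t$. It tends to $h^+-h^-$ as $t\to\infty$, and the local index theorem gives
the right hand side as $t\to0$.

\subsection{The surgery formula}
We set
$$\mu_\kappa:=\mu(\HH^2_\kappa\times S^2),\qquad\kappa\in[0,1].$$
The product $\HH^2_1\times S^2$ is conformal to $S^4\setminus S^1$, so
$\mu_1=8\sqrt6\,\pi$.

\begin{theorem}[\cite{Kob,ADH1,ADH2}]\label{surgery}
Let $N$ and $N'$ be closed $4$-manifolds with positive Yamabe invariants.
\begin{enumerate}[\rm(a)]
\item $\sigma(N\#N')\ge\min\{\sigma(N),\sigma(N')\}$, and a $0$-dimensional
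surgery does not decrease $\sigma(N)$.
\item If $N^\#$ is obtained from $N$ by a $1$-dimensional surgery, then
$$\sigma(N^\#)\ge\min\{\sigma(N),\Lambda_{4,1}\},\qquad\text{where }
\Lambda_{4,1}\ge\inf_{\kappa\in[0,1]}\mu_\kappa .$$
\end{enumerate}
\end{theorem}

The surgery inequality in (b) is proved in \cite{ADH1} and the comparison with
$\mu_\kappa$ in \cite{ADH2}. The two are used together in this form in
\cite{ADH3}.

\section{An upper bound from admissible classes}\label{upper}

For integral characteristic classes the following estimate is that of
\cite{GL}.

\begin{proposition}\label{bound}
Let $c$ be admissible and let $g$ be any metric on $M$.
\begin{enumerate}[\rm(a)]
\item If $c^2>\sign(M)$, then $\mu(M,g)\le4\sqrt2\,\pi\,|c^+|$.
\item If $c^2<\sign(M)$, then $\mu(M,g)\le4\sqrt2\,\pi\,|c^-|$.
\end{enumerate}
Both inequalities are strict if $\pi_1(M)$ is infinite.
\end{proposition}

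\begin{proof}
Reversing the orientation exchanges the two statements, so we prove (a). Let
$\gamma$ be the harmonic representative of $c$, and put
$V:=4\sqrt2\,\pi|\gamma^+|_g$. This is a Lipschitz function with
$\|V\|_{L^2}=4\sqrt2\,\pi|c^+|$. We assume $\mu(M,g)\ge\|V\|_{L^2}$, and we will
show that equality holds and that $\pi_1(M)$ is finite.

For every smooth function $f$, H\"older's inequality gives
\begin{equation}\label{holder}
\int_Mf(L_g-V)f\,dv_g\ge\bigl(\mu(M,g)-\|V\|_{L^2}\bigr)\|f\|_{L^4}^2 .
\end{equation}
So the first eigenvalue $\lambda$ of $L_g-V$ is non-negative. Let
$u\in C^{2,\alpha}(M)$ be a positive first eigenfunction and let
$\hat g:=u^2g$. Since $|\gamma^+|_{\hat g}=u^{-2}|\gamma^+|_g$, we have
\begin{equation}\label{gauge}
\Scal_{\hat g}-4\sqrt2\,\pi|\gamma^+|_{\hat g}=u^{-3}(L_g-V)u=\lambda u^{-2}.
\end{equation}

By Theorem~\ref{index} we have $h^+>0$. Hence $(\wM,g)$ carries a non-zero
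harmonic $L^2$-spinor $\varphi$ of positive chirality. By conformal covariance,
$\psi:=u^{-3/2}\varphi$ is harmonic for $\hat g$. It is square integrable
because $u$ is bounded above and below.

From now on all quantities refer to $\hat g$. The
Schr\"odinger--Lichnerowicz formula \cite[Appendix D]{LM} reads
$$D^2=\nabla^*\nabla+\tfrac14\Scal_{\hat g}-\pi i\,\gamma\,\cdot .$$
On positive spinors only $\gamma^+$ acts, and $i\gamma^+$ has the eigenvalues
$\pm\sqrt2\,|\gamma^+|$. By \eqref{gauge}, every compactly supported Lipschitz
function $\chi$ on $\wM$ therefore satisfies
$$\int_{\wM}\Bigl(|\nabla(\chi\psi)|^2+\frac{\lambda}{4u^2}|\chi\psi|^2\Bigr)
\le\int_{\wM}|D(\chi\psi)|^2=\int_{\wM}|d\chi|^2|\psi|^2 .$$
As $\wM$ is complete, we may let $\chi$ tend to $1$ with $\sup|d\chi|\to0$.
This shows that $\lambda=0$ and that $\psi$ is parallel.

Now \eqref{holder} with $f=u$ gives $\mu(M,g)=\|V\|_{L^2}$. Moreover $|\psi|$ is
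a non-zero constant in $L^2(\wM)$. Thus $\wM$ has finite volume and $\pi_1(M)$
is finite.
\end{proof}

\section{The threshold for $1$-dimensional surgery}\label{lower}

\begin{proposition}\label{threshold}
$\displaystyle\inf_{\kappa\in[0,1]}\mu_\kappa>8\sqrt5\,\pi$.
\end{proposition}

We first reduce to $\kappa=0$. The idea of comparing $\mu_\kappa$ with $\mu_0$
and $\mu_1$ by symmetrization is taken from \cite{ADH3}.

Let $u\ge0$ be a test function on $\HH_\kappa^2\times S^2$. For each $y\in S^2$
replace $u(\cdot,y)$ by its symmetric decreasing rearrangement. This preserves
all $L^p$-norms. It does not increase the Dirichlet integral along
$\HH^2_\kappa$, by the P\'olya--Szeg\H o inequality. It does not increase the
one along $S^2$ either, because rearrangement is a contraction of $L^2$. So we
may restrict to functions $u(A,y)$, where $A$ is the area of the centered disc
whose boundary passes through the given point of $\HH^2_\kappa$.

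A disc of area $A$ has perimeter $(4\pi A+\kappa^2A^2)^{1/2}$. Write
$u'=\partial_Au$, and let $d_y$ be the differential along $S^2$. Integrals
without a specified domain are taken over $[0,\infty)\times S^2$. The numerator
of the Yamabe quotient is
$$E_\kappa(u)=\int\Bigl(6(4\pi A+\kappa^2A^2)u'^2+6|d_yu|^2+(2-2\kappa^2)u^2\Bigr),$$
and the denominator $(\int u^4)^{1/2}$ does not involve $\kappa$. Since
$E_\kappa=(1-\kappa^2)E_0+\kappa^2E_1$, we obtain
$$\mu_\kappa\ge(1-\kappa^2)\mu_0+\kappa^2\mu_1 .$$
Proposition~\ref{threshold} is thus a consequence of the next lemma.

\begin{lemma}
$\mu_0>8\sqrt5\,\pi$.
\end{lemma}

\begin{proof}
Suppose that $\mu_0\le8\sqrt5\,\pi$. The manifold $\R^2\times S^2$ is
homogeneous with positive scalar curvature, and $\mu_0<\sigma(S^4)$. Hence
$\mu_0$ is positive and is attained in $H^1(\R^2\times S^2)$, see \cite{Gr}.
After rearranging a minimizer and multiplying it by a constant, we get a smooth
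positive minimizer $u(A,y)$ with
\begin{equation}\label{EL}
-24\pi(Au')'+6\Delta_yu+2u=12u^3 .
\end{equation}
By elliptic estimates $u$ tends to $0$ at infinity. The maximum principle and
elliptic estimates then show that $u$ and its derivatives decay exponentially
in $\sqrt A$. This justifies the integrations by parts below. Put
\begin{align*}
x&:=\int u^4, & T&:=24\pi\int Au'^2, & S&:=\int\bigl(6|d_yu|^2+2u^2\bigr), & U&:=\int u^2,\\
Z&:=\int Au^4, & I&:=24\pi\int A^2u'^2, & J&:=\int A\bigl(6|d_yu|^2+2u^2\bigr).
\end{align*}
We have $T+S=12x$, so $\mu_0=12\sqrt x$, and our assumption becomes
\begin{equation}\label{xsmall}
x\le\tfrac{20}9\pi^2 .
\end{equation}
We will estimate the number $z:=Z/(\pi x)$ from both sides.

\smallskip
\noindent{\bf Step 1. Integral identities.}
For $u_t(A,y):=u(A/t,y)$ we have $E_0(u_t)=T+tS$ and $\int u_t^4=tx$. The
Yamabe quotient of $u_t$ is minimal at $t=1$, hence
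\begin{equation}\label{TS}
T=S=6x .
\end{equation}
We multiply \eqref{EL} first by $Au$ and then by $A^2u'$, and integrate. This
gives
$$I-12\pi U+J=12Z,\qquad \tfrac12I-J=-6Z .$$
Adding the two identities, we find
\begin{equation}\label{poho}
I=8\pi U+4Z .
\end{equation}

\smallskip
\noindent{\bf Step 2. We have $z\ge6/5$.}
We use $u_t$ as a test function on $\HH^2_1\times S^2$. By \eqref{TS} and
\eqref{poho},
$$E_1(u_t)=T+t\Bigl(\frac I{4\pi}+S-2U\Bigr)=6x+t(6+z)x .$$
Thus $\mu_1\sqrt{tx}\le6x+t(6+z)x$ for all $t>0$. The choice $t=6/(6+z)$ yields
$$384\pi^2=\mu_1^2\le24(6+z)x .$$
With \eqref{xsmall} we get $6+z\ge36/5$.

\smallskip
\noindent{\bf Step 3. An upper bound for $z$.}
For $y\in S^2$ consider the function $\phi(r):=e^{r/2}u(e^r,y)$ on $\R$, and set
\begin{align*}
m(y)&:=\int_\R\phi^2\,dr=\int_0^\infty u^2\,dA,\\
e(y)&:=\int_\R\Bigl(\frac{d\phi}{dr}\Bigr)^2dr=\int_0^\infty A^2u'^2\,dA-\frac{m(y)}4 .
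\end{align*}
The one-dimensional Gagliardo--Nirenberg inequality with Sz.-Nagy's sharp
constant \cite{Na} states that
$$\int_0^\infty Au^4\,dA=\int_\R\phi^4\,dr\le\frac1{\sqrt3}\,m(y)^{3/2}e(y)^{1/2}.$$
Integrating over $S^2$ and using the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{CS}
Z^2\le\frac13\int_{S^2}m^3\int_{S^2}e .
\end{equation}
By \eqref{poho} and $2U\le S=6x$, the second factor satisfies
\begin{equation}\label{ebound}
\int_{S^2}e=\frac I{24\pi}-\frac U4=\frac U{12}+\frac Z{6\pi}
\le x\Bigl(\frac14+\frac z6\Bigr).
\end{equation}
For the first factor we use the sharp Sobolev inequality
$\|f\|_6^2\le\|f\|_2^2+2\|df\|_2^2$ on $S^2$, in which the norms refer to the
measure of total mass $1$, see \cite{Be}. We apply it to $f=\sqrt m$, which
satisfies $|df|^2\le\int_0^\infty|d_yu|^2\,dA$. The result is
\begin{equation}\label{mbound}
\Bigl(\frac1{4\pi}\int_{S^2}m^3\Bigr)^{1/3}
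\le\frac1{4\pi}\Bigl(U+2\int|d_yu|^2\Bigr)\le\frac S{8\pi}=\frac{3x}{4\pi}.
\end{equation}
Inserting \eqref{ebound} and \eqref{mbound} into \eqref{CS}, and then using
\eqref{xsmall}, we arrive at
$$z^2\le\frac{9x^2}{16\pi^4}\Bigl(\frac14+\frac z6\Bigr)
\le\frac{25}9\Bigl(\frac14+\frac z6\Bigr).$$
Finally we divide by $z^2$ and use Step~2. This gives
$$1\le\frac{25}9\Bigl(\frac{25}{144}+\frac5{36}\Bigr)=\frac{125}{144},$$
a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofmain}

Since the spherical intersection form has rank one, we can orient $M$ in such a
way that
$$s\cdot s=d\,\ell(s)^2\qquad\text{for all }s\in P(M),$$
where $d$ is a positive integer and $\ell:P(M)\to\Z$ is a surjective
homomorphism. We extend $\ell$ linearly to the real span $P_\R$ of $P(M)$.

\begin{lemma}\label{selfdual}
For every metric $g$ on $M$ there is a non-zero admissible class $c\in H_g^+$
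with $|c|\le3$.
\end{lemma}

\begin{proof}
Let $j=3$ if $d$ is odd and $j=2$ if $d$ is even. By \eqref{square}, every
$s\in P_\R$ satisfies
$$\ell(s)^2\le s\cdot s\le|s^+|^2 .$$
Hence $s^+\mapsto j\ell(s)$ is a well-defined linear functional of norm at most
$3$ on the subspace $\{s^+:s\in P_\R\}$ of $H^+_g$. It is represented by a class
$c$ in this subspace with $|c|\le3$. As $c$ is self-dual,
$$c\cdot s=c\cdot s^+=j\ell(s)\qquad\text{for all }s\in P(M).$$
This is an integer congruent to $d\,\ell(s)^2$ modulo $2$, and it does not
vanish identically.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(a) Fix a metric $g$ and take $c$ from Lemma~\ref{selfdual}. Then
$0<c^2=|c|^2\le9$. There are four cases.

\emph{Case 1: $c^2>\sign(M)$.} Proposition~\ref{bound}(a) gives
$\mu(M,g)\le12\sqrt2\,\pi$.

\emph{Case 2: $c^2<\sign(M)$.} Since $c^-=0$, Proposition~\ref{bound}(b) gives
$\mu(M,g)\le0$.

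\emph{Case 3: $c^2=\sign(M)=1$.} The class $3c$ is admissible and self-dual,
and it has length $3$. So Case~1 applies to it.

\emph{Case 4: $c^2=\sign(M)\ge2$.} The kernel of $\ell$ in $P_\R$ is isotropic,
so its dimension is at most $b^-$. Therefore
$$\dim P_\R\le b^-+1<b^+ ,$$
and there is a non-zero $a\in H_g^+$ with $a\cdot s=0$ for all $s\in P_\R$.
Choose its sign so that $a\cdot c\ge0$. For $\varepsilon>0$ the class
$c+\varepsilon a$ is admissible, and its square exceeds $\sign(M)$. We apply
Proposition~\ref{bound}(a) and let $\varepsilon\to0$. Again
$\mu(M,g)\le12\sqrt2\,\pi$.

As $g$ was arbitrary, (a) follows.

\smallskip
(b) We have $\sigma(\CP)=12\sqrt2\,\pi<8\sqrt5\,\pi$. By Theorem~\ref{surgery}
and Proposition~\ref{threshold}, the inequality $\sigma\ge12\sqrt2\,\pi$ is
preserved by each of the surgeries. Together with (a) this gives equality.

Surgery preserves the signature, so $|\sign(M)|=1$ and Case~4 does not occur.
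If $\pi_1(M)$ is infinite, Proposition~\ref{bound} gives a strict inequality in
the other three cases. Hence $\mu(M,g)<12\sqrt2\,\pi$ for every $g$.
\end{proof}

For the applications we need one topological remark. The universal covering of
$N\#\CP$ is the connected sum of $\widetilde N$ with one copy of $\CP$ for each
element of $\pi_1(N)$. By the Hurewicz theorem,
\begin{equation}\label{Psum}
P(N\#\CP)=P(N)\oplus\Z E,
\end{equation}
where $E$ is the class of a line. The sum is orthogonal and $E^2=1$.

\begin{proof}[Proof of Corollary~\ref{groups}]
Let $W$ be an oriented $5$-dimensional handlebody with one $0$-handle, $p$
handles of index $1$, and $q$ handles of index $2$ attached along the relators.
Its boundary $N$ is obtained from $S^4$ by $p$ surgeries of dimension $0$ and
$q$ surgeries of dimension $1$. We have $\pi_1(N)\cong\pi_1(W)\cong\Gamma$.

The Euler characteristic of $W$ is
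$$1-p+q=1-b_1(\Gamma)+b_2(W),$$
so the hypothesis means that $b_2(W)=b_2(\Gamma)$. By Hopf's exact sequence
$$\pi_2(W)\to H_2(W;\Z)\to H_2(\Gamma;\Z)\to0,$$
every sphere in $W$ is zero in $H_2(W;\R)$. Thus $P(N)$ lies in the kernel of
$H_2(N;\R)\to H_2(W;\R)$, and the intersection form of $N=\partial W$ vanishes
on this kernel.

By \eqref{Psum}, the spherical intersection form of $M:=N\#\CP$ has rank one.
Performing the surgeries inside a ball of $\CP$, we see that
Theorem~\ref{main}(b) applies to $M$.
\end{proof}

\section{Ruled surfaces}\label{surfaces}

\begin{proof}[Proof of Theorem~\ref{ruled}]
Let $\Sigma$ be the base of $X$. The structure group of $X$ reduces to
$\mathrm{SO}(3)$, so $X$ bounds a $3$-disc bundle over $\Sigma$. This bundle has
a decomposition with one $0$-handle and otherwise only handles of index $1$ and
$2$. Hence $X$ is obtained from $S^4$ by surgeries of dimensions $0$ and $1$.
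Theorem~\ref{surgery} and Proposition~\ref{threshold} give
$\sigma(X)>8\sqrt5\,\pi$. Then Theorem~\ref{surgery}(a) gives
$\sigma(X_k)\ge12\sqrt2\,\pi$ for all $k$.

Now let $k\ge1$, and let $M$ be $X_k$ with the opposite orientation. Then
$\sign(M)=k$ and $b^-(M)=1$. Since $\pi_2(\Sigma)=0$, the group $\pi_2(X)$ is
generated by the fibre. By \eqref{Psum}, $P(M)$ is generated by the fibre class
$F$ and the exceptional classes $E_1,\dots,E_k$, where
$$F^2=0,\qquad F\cdot E_i=0,\qquad E_i\cdot E_j=\delta_{ij}.$$
It follows that for every \emph{real} number $t$ the class
$$c_t:=3E_1+E_2+\dots+E_k+tF$$
is admissible, with $c_t^2=k+8>\sign(M)$.

Let $g$ be any metric. Since $F\ne0$ and $F^2=0$, we have $F^-\ne0$. As $H_g^-$
is a line, there is a $t$ with $c_t^-=0$. For this $t$ we have
$|c_t^+|^2=k+8$, and Proposition~\ref{bound} gives
$$\mu(M,g)<4\sqrt2\,\pi\sqrt{k+8}=4\pi\sqrt{2k+16}.$$
For $k=1$ the right hand side is $12\sqrt2\,\pi$.
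\end{proof}

\begin{remark}
For these manifolds the $L^2$-index theorem can be avoided. If $t$ is rational,
$c_t$ becomes an integral characteristic class on a finite covering of $M$
induced by a suitable covering of $\Sigma$. The ordinary index theorem provides
a harmonic spinor there, and the pointwise identity \eqref{gauge} lifts to the
covering. This proves $\mu(M,g)\le4\sqrt2\,\pi|c_t^+|$ for rational $t$, and by
continuity for all $t$.
\end{remark}

If the base is a sphere, the parameter $t$ has to be an even integer. We can
then only make the anti-self-dual part small, and we must use both orientations.

\begin{proof}[Proof of Theorem~\ref{delpezzo}]
The lower bound follows from Theorem~\ref{surgery}(a).

Let $M=\CP\#2\CPb$ with its complex orientation, so that $b^+=1$ and
$\sign(M)=-1$. Call a basis $(F,B,E)$ of $H_2(M;\Z)$ \emph{standard} if
$$F^2=B^2=F\cdot E=B\cdot E=0,\qquad F\cdot B=1,\qquad E^2=-1 .$$
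Such bases exist because $M\cong(S^2\times S^2)\#\CPb$. The admissible classes
are the integral classes congruent to $E$ modulo $2$.

Fix a metric $g$ and a generator $\omega$ of $H^+_g$. By \eqref{square}, only
finitely many integral classes of square zero have a pairing with $\omega$ below
a given bound in absolute value, and this pairing vanishes only for the zero
class. So we can choose a standard basis for which $\omega\cdot F$ is positive
and minimal. We normalize $\omega$ by $\omega\cdot F=1$.

The substitutions $E\mapsto-E$ and
$$(B,E)\mapsto(B+2jE+2j^2F,\;E+2jF),\qquad j\in\Z,$$
preserve standard bases. We may therefore assume that
$a:=\omega\cdot E\in[0,1]$. With $b:=\omega\cdot B$ we have
$$\omega=bF+B-aE,\qquad w:=\omega^2=2b-a^2>0 .$$
In particular $b>0$. The basis $(B,F,E)$ is standard too, so minimality gives
$b\ge1$, and hence $w\ge1$. Every class $c$ satisfies
$|c^+|^2=(c\cdot\omega)^2/w$.

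Suppose first that $w\le4$. The admissible class $c=2F+2B-E$ has
$c^2=7>\sign(M)$, and
$$0<c\cdot\omega=w+2+a^2-a\le w+2 .$$
Since $1\le w\le4$, we get $|c^+|^2\le(w+2)^2/w\le9$. By
Proposition~\ref{bound}(a), $\mu(M,g)\le12\sqrt2\,\pi$.

Suppose now that $w\ge4$. Choose $j\in\{0,1\}$ with $|3a-2j|\le1$. The
admissible class $c=3E-2jF$ has $c^2=-9<\sign(M)$, and
$$|c^-|^2=9+\frac{(3a-2j)^2}{w}\le\frac{37}4 .$$
By Proposition~\ref{bound}(b), $\mu(M,g)\le2\sqrt{74}\,\pi$.
\end{proof}

\end{document}
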